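# Orthogonal double covers by trees of bounded degree

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that for every $\Delta$ and all sufficiently large $n$, the complete graph $K_n$ has an orthogonal double cover by any given $n$-vertex tree of maximum degree at most $\Delta$. This confirms the 1997 conjecture of Gronau, Mullin and Rosa for large trees of bounded degree. In particular, every large complete graph has an orthogonal double cover by Hamilton paths. The covers we find are cyclic.

## 1. Introduction

Spanning subgraphs $G_1,\dots,G_n$ of $K_n$ form an *orthogonal double cover* (ODC) if every edge of $K_n$ lies in exactly two of them and every two of them share exactly one edge. If all are isomorphic to $G$, we speak of an ODC *by* $G$. These designs arose from questions on cycle decompositions and on relational databases; see the survey [4]. Each $G_i$ must have $n-1$ edges, so the only connected candidates are trees. The central conjecture about them was posed in [5].

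**Conjecture 1** (Gronau, Mullin and Rosa). *If $T$ is a tree on $n\ge2$ vertices other than the path on four vertices, then $K_n$ has an ODC by $T$.*

The conjecture is known for small trees and for certain trees of small diameter [4, 5]. The case of Hamilton paths is older than the conjecture. It was studied by Heinrich and Nonay [8], Horton and Nonay [9], Anderson and Leonard [2], and Hartmann, Leck and Leck [7], among others. Their algebraic and recursive constructions give infinite families of orders, but the problem remained open for general $n$.

The first result for general trees is due to Montgomery, Pokrovskiy and Sudakov [14]. They showed that if $n$ is a power of two and $T$ has $(1-o(1))n$ vertices, then $K_n$ contains $n$ copies of $T$ which cover each edge at most twice and pairwise share at most one edge. Müyesser and Pokrovskiy [16] characterised the bounded degree trees that have a spanning rainbow embedding in the sum colouring of a large abelian group. For the group $\mathbb Z_2^k$ this gives exact ODCs by the trees meeting their conditions, which paths do not. To our knowledge these are the strongest general results, and both need $n$ to be a power of two.

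### 1.1. Our results

We treat every large order and every tree of bounded degree.

**Theorem 2.** *For every $\Delta$ there is $n_0$ such that, for each $n\ge n_0$ and each $n$-vertex tree $T$ of maximum degree at most $\Delta$, the graph $K_n$ has an ODC by $T$.*

**Corollary 3.** *For all sufficiently large $n$, the graph $K_n$ has an ODC by Hamilton paths.*

Our covers consist of the translates of one tree in $\mathbb Z_n$. Call $d\in\mathbb Z_n$ *proper* if $2d\neq0$.

**Definition 4** (orthogonal labelling). For $x\in \mathbb Z_n$ and proper $d,s$, the edges $\{x,x+d\}$ and $\{x+s,x+s+d\}$ form a *pair* with *length* $\pm d$ and *shift* $\pm s$. A *system* is a set of pairs in which no length and no shift occurs twice. For even $n$, an edge $\{x,x+n/2\}$ is *special*.

An *orthogonal labelling* of an $n$-vertex tree $T$ is a bijection $f:V(T)\to\mathbb Z_n$ such that the edges of $f(T)$ are those of a system, together with one special edge if $n$ is even.

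**Theorem 5** (main result). *For every $\Delta$ there is $n_0$ such that every tree on $n\ge n_0$ vertices of maximum degree at most $\Delta$ has an orthogonal labelling.*

Our use of terminals comes from the work of Allen, Böttcher, Clemens, Hladký, Piguet and Taraz [1] on the tree packing conjecture. They leave short paths unembedded and anchor their ends at prescribed terminals. Finishing the spanning trees then becomes a local problem: after a parity correction, the leftover has to be decomposed into copies of one four-vertex configuration. Our last two stages resemble this, with pairs as the configurations.

In [1] the final decomposition comes from Keevash's theory of designs. That theory does not give translation-invariant decompositions, so we construct ours by Montgomery's distributive absorption [13]. Müyesser and Pokrovskiy [15, 16] have used this method before for problems in groups with zero-sum constraints.

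### 1.2. Optimality

The path on four vertices shows that some lower bound on $n$ is needed. Theorem 5 also does not extend to all bounded degree graphs with $n-1$ edges. To see this, let $n\equiv2\pmod 4$ and add up $x+y$ over all edges $xy$. Each pair contributes an even amount and the special edge an odd amount, so some vertex must have odd degree.

The degree bound is a limitation of our proof. We do not settle Conjecture 1 for trees of unbounded degree.

### 1.3. Organisation

Section 2 deduces Theorem 2, and Section 3 outlines the proof of Theorem 5. Section 4 constructs the absorbers and Section 5 collects tools. Section 6 states five lemmas, for Stages A–E, which together give Theorem 5. Section 7 proves an extension lemma needed in two of the stages. The stage lemmas are proved in Sections 8–12, and Section 13 contains concluding remarks.

## 2. Deducing the double cover results from the main theorem

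*Proof of Theorem 2.* Let $f$ be an orthogonal labelling of $T$. Its system has $\lfloor (n-1)/2\rfloor$ pairs, so every length and every shift occurs exactly once. Consider the trees $f(T)+g$ for $g\in\mathbb Z_n$.

A non-special edge of $K_n$ is a translate of exactly two edges of $f(T)$, each in one way. A special edge is a translate of the special edge of $f(T)$ in two ways. So every edge is covered twice.

For $g\ne h$, the common edges of $f(T)+g$ and $f(T)+h$ correspond to the edges $e$ of $f(T)$ for which $e+g-h$ is also in $f(T)$. If $g-h$ is proper, there is exactly one such $e$, and it lies in the pair with shift $\pm(g-h)$. If $g-h=n/2$, only the special edge qualifies. ∎

Corollary 3 is the case $\Delta=2$.

## 3. Outline of the proof of our main theorem

A labelling consumes three kinds of *resources*: the *labels*, which are the elements of $\mathbb Z_n$, the lengths, and the shifts. Length $\pm d$ and shift $\pm d$ are different resources. We usually omit the sign. Every resource has to be used exactly once.

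We set aside a small random *reserve* of resources. In a small subtree we remove either some leaves or some bare paths, and we fix the labels of the *terminals* at which the missing edges will be attached. Stage A labels the rest of this subtree.

Stage B labels almost all of $T$ and uses almost all resources outside the reserve. Stage C uses up the remaining ones inside a second small subtree, with help from the reserve. Stage D corrects a parity.

What is then left is an unpredictable part of the reserve. In Stage E we divide it into sets of bounded size, and each set is turned into pairs by an absorber attached to the terminals. The only obstruction to absorbing a set is a *charge* in $\mathbb Z_n/4\mathbb Z_n$. We pass the charge along a chain and cancel it at the end, using the parity from Stage D and the position of the special edge.

## 4. Absorbers

An element of $\mathbb Z_n$ is *even* if it lies in $2\mathbb Z_n$. For odd $n$ every element is even. Parity does not depend on sign, and neither does the class of $2d$ modulo $4\mathbb Z_n$.

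A *task of size $k$* consists of $2k$ ordered edges $(x_i,y_i)$, which may share labels, $k$ distinct lengths $d_j$, and $k$ distinct shifts $s_j$. Its *charge* is
$$\sum_i(x_i+y_i)+2\sum_j(d_j+s_j)\in\mathbb Z_n/4\mathbb Z_n .$$

**Definition 6** (absorber). An *absorber* for a task is a set $\mathcal A$ of resources not occurring in the task, together with two systems, Off and On, such that the following hold.

(a) Off uses exactly the lengths and shifts of $\mathcal A$. Its edges form a perfect matching on the labels of $\mathcal A$.

(b) On uses exactly the lengths and shifts of $\mathcal A$ and of the task. Its edges are $x_ix_i^*$ and $y_iy_i^*$, for $4k$ distinct labels $x_i^*,y_i^*\in\mathcal A$, and a perfect matching on the other labels of $\mathcal A$.

(c) The labels of $\mathcal A$ can be divided into *parent labels* and *leaf labels* so that every edge of Off or On inside $\mathcal A$ joins the two classes, each $x_i^*$ is a leaf label, and each $y_i^*$ is a parent label.

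**Proposition 7.** *For every $k$ there is $C$ such that the following holds for large $n$. Given a task of size $k$ and charge zero, and a set $W$ of at most $n/C$ resources, the task has an absorber with at most $C$ resources, none of them in $W$.*

We shall describe new resources by boundedly many integer linear forms in some parameters, plus constants. A nonzero form with bounded coefficients takes any given value with probability $O(1/n)$ when the parameters are uniformly random.

Suppose the linear parts are nonzero, and distinct within each kind of resource (up to sign for lengths and shifts). Then the parameters can be chosen so that all new resources are distinct and avoid $W$, and all new lengths and shifts are proper. We can also keep boundedly many further nonconstant expressions from vanishing. We call such a choice *generic*. Resources that are given or already chosen are always added to $W$.

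Let $\mathcal L,\mathcal L'$ be disjoint sets of lengths and shifts. An *exchange* $\mathcal L\leftrightarrow\mathcal L'$ is a set $\mathcal E$ of further resources with two systems, each forming a perfect matching on the labels of $\mathcal E$. One system uses exactly the lengths and shifts in $\mathcal E\cup\mathcal L$, and the other exactly those in $\mathcal E\cup\mathcal L'$. If $\mathcal E_1$ and $\mathcal E_2$ are otherwise disjoint exchanges $\mathcal L\leftrightarrow\mathcal L''$ and $\mathcal L''\leftrightarrow\mathcal L'$, then $\mathcal E_1\cup\mathcal L''\cup\mathcal E_2$ is an exchange $\mathcal L\leftrightarrow\mathcal L'$.

**Lemma 8.** *For all $k,l\ge1$ there is $C$ such that the following holds for large $n$. Let $\mathcal L,\mathcal L'$ be disjoint, each with $k$ lengths and $l$ shifts, and suppose the sums of their elements have the same parity. For any set $W$ of at most $n/C$ resources there is an exchange $\mathcal L\leftrightarrow\mathcal L'$ of size at most $C$ avoiding $W$.*

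*Proof.* Write $(d,s)$ for the set consisting of length $d$ and shift $s$. Suppose $(d,s)$ and $(d+t,s+t)$ are disjoint and $d+s+t\ne0$. For any $q$, the labels
$$q_1=q,\qquad q_2=q+s,\qquad q_3=q+s+t,\qquad q_4=q+s+t+d$$
are distinct. Write $q_i'=q_i+a$, and choose $a$ and $q$ generically. Let $\mathcal E$ consist of these eight labels, length $a$ and shift $a$. The two systems
$$\big\{\{q_1q_1',\,q_2q_2'\},\ \{q_3q_4,\,q_3'q_4'\}\big\}\quad\text{and}\quad\big\{\{q_1q_1',\,q_3q_3'\},\ \{q_2q_4,\,q_2'q_4'\}\big\}$$
show that $\mathcal E$ is an exchange $(d,s)\leftrightarrow(d+t,s+t)$. We call it a *prism*.

Now let $k=l=1$, with $\mathcal L=(d,s)$ and $\mathcal L'=(d',s')$. Choose $c$ with $2c=d'-d+s+s'$. For generic $g,h$, take the four prisms
$$\begin{aligned}(d,s)&\leftrightarrow(d+h,\ s+h),& (d+h,-s-h)&\leftrightarrow(d+c+g+h,\ c-s+g-h),\\ (d',s')&\leftrightarrow(d'+g,\ s'+g),& (d'+g,-s'-g)&\leftrightarrow(d+c+g+h,\ s-c-g+h).\end{aligned}$$
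The values of $t$ are $h$, $g+c$, $g$ and $h+c+d-d'$, all nonconstant. The intermediate lengths have linear parts $h,g+h,g$, and the intermediate shifts have linear parts $h,g-h,g$. So a generic choice makes all four prisms valid. As shifts are defined up to sign, they compose to the required exchange.

For $k+l>2$ we use induction. Take $e\in\mathcal L$ and $e'\in\mathcal L'$ of a kind that occurs at least twice, and $x\in\mathcal L$ of the other kind. Choose a new resource $x'$ of the same kind as $x$, with $e+x+e'+x'$ even. The union of $\{x'\}$ and disjoint exchanges
$$\{e,x\}\leftrightarrow\{e',x'\}\quad\text{and}\quad(\mathcal L\setminus\{e,x\})\cup\{x'\}\leftrightarrow\mathcal L'\setminus\{e'\}$$
is an exchange $\mathcal L\leftrightarrow\mathcal L'$. ∎

*Proof of Proposition 7.* As the charge is zero, we can order the edges so that $x_{2j-1}+y_{2j-1}+x_{2j}+y_{2j}$ is even for every $j$. We treat the $4k$ ends $z$ of the edges as distinct objects, even when their labels agree. Each end gets elements $a_z$ and $\sigma_z$, and we write $z'=z+2a_z$. All of these elements are free parameters, except that
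$$a_{y_{2j}}=a_{x_{2j}}+a_{y_{2j-1}}-a_{x_{2j-1}}+c_j,\qquad\text{where } 2c_j=(y_{2j-1}-x_{2j-1})-(y_{2j}-x_{2j}).$$
Then $x'_{2j-1}y'_{2j-1}$ and $x'_{2j}y'_{2j}$ form a pair $\Pi_j$, with length $\lambda_j=y'_{2j-1}-x'_{2j-1}$ and shift $\mu_j=x'_{2j}-x'_{2j-1}$.

For each end $z$, consider the edge $\{z+\sigma_z,\,z+\sigma_z+a_z\}$. With $\{z,z+a_z\}$ it forms a pair $\Pi_z^{\rm on}$ of shift $\sigma_z$. With $\{z+a_z,z'\}$ it forms a pair $\Pi_z^{\rm off}$ of shift $\sigma_z-a_z$. Both pairs have length $a_z$.

The new resources are

- the labels $z+a_z$, $z'$, $z+\sigma_z$ and $z+\sigma_z+a_z$,
- the lengths $a_z$ and $\lambda_j$,
- the shifts $\sigma_z$, $\sigma_z-a_z$ and $\mu_j$.

Their linear parts are nonzero and distinct in the required sense, so a generic choice of parameters exists.

Put $S=\sum_z a_z+\sum_j(\lambda_j+\mu_j+d_j+s_j)$. The four labels of $\Pi_j$ sum to $2\lambda_j+2\mu_j$ modulo $4\mathbb Z_n$. Since the charge is zero, this gives $2S\in4\mathbb Z_n$. Hence $S$ is even unless $n\equiv2\pmod4$. In that case the parity of $S$ does not depend on the free parameters, and we make it even by replacing $c_1$ with $c_1+n/2$ if necessary.

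Lemma 8 now gives an exchange between
$$\mathcal L=\{\text{lengths }d_j\}\cup\{\text{shifts }s_j,\ \sigma_z-a_z\}\quad\text{and}\quad\mathcal L'=\{\text{lengths }\lambda_j\}\cup\{\text{shifts }\mu_j,\ \sigma_z\}.$$
Let $\mathcal A$ consist of this exchange and the new resources above. Let On consist of all $\Pi_z^{\rm on}$, all $\Pi_j$, and the system of the exchange that uses $\mathcal L$. Let Off consist of all $\Pi_z^{\rm off}$ and the system that uses $\mathcal L'$. Then (a) and (b) hold with $z^*=z+a_z$.

Inside $\mathcal A$, the edges of the two systems form the paths $x_i^*x_i'y_i'y_i^*$, together with even cycles and doubled edges. This gives (c). ∎

The next lemma lets us place an absorber inside a path. It uses the classical patterned one-factorisation.

**Lemma 9.** *Let $M_1,M_2$ be perfect matchings on a nonempty set $A$. There are $\alpha,\omega\in A$ and a perfect matching $J$ on $A\setminus\{\alpha,\omega\}$ such that both $J\cup M_1$ and $J\cup M_2$ are Hamilton paths from $\alpha$ to $\omega$.*

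*Proof.* Identify a component of $M_1\cup M_2$ with $\mathbb Z_{2h}$, so that $M_1$ joins $2i$ to $2i+1$ and $M_2$ joins $2i$ to $2i-1$. Join $i$ to $-i$ for $0<i<h$. Together with $M_1$, these edges form the path $0,1,-1,-2,2,3,\dots,h$ through the component. The map $i\mapsto-i$ shows that with $M_2$ they also form such a path from $0$ to $h$. Now link the components in series. ∎

Finally, we need the templates of Montgomery.

**Lemma 10** ([13]). *For all large $h$ there is a bipartite graph of maximum degree at most $40$, with classes $X$ and $Y\mathbin{\dot\cup} Z$, where $|X|=3h$ and $|Y|=|Z|=2h$, such that $X$ has a perfect matching to $Y\cup Z'$ for every $h$-subset $Z'$ of $Z$.*

## 5. Probabilistic tools and richness

**Lemma 11** (McDiarmid [12]). *Let $\xi$ be a function of $N$ independent random variables which changes by at most $c$ when one variable changes. Then $\mathbf P(|\xi-\mathbf E\xi|\ge t)\le2\exp(-2t^2/(c^2N))$.*

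**Theorem 12** (Kahn [10]). *For each $\varepsilon>0$ there is $\delta>0$ such that the following holds. Give the edges of a $6$-uniform hypergraph nonnegative weights with total $w$. If the weight at each vertex is at most $1$, and the weight at each two distinct vertices is at most $\delta$, then there is a matching of size at least $(1-\varepsilon)w$.*

Fix $\Delta\ge2$. A *form* is a label, length or shift $\epsilon t+c$ that depends on a variable $t\in\mathbb Z_n$, where $\epsilon\in\{\pm1,\pm2\}$ and $c\in\mathbb Z_n$. For lengths and shifts we identify a form with its negative. A form takes each value at most four times, and two different forms agree for at most eight values of $t$.

**Definition 13** (rich). A set $\mathcal R$ of resources is *$\gamma$-rich* if, for any at most $4\Delta$ different forms and any coset of $2\mathbb Z_n$, at least $\gamma n$ values of $t$ in the coset make the forms distinct members of $\mathcal R$.

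For large $n$, the set of all resources is $\frac13$-rich. Deleting $x$ resources from a $\gamma$-rich set leaves a $(\gamma-16\Delta x/n)$-rich set.

**Lemma 14.** *For fixed $p\in(0,1)$ and large $n$, there is a $\frac13p^{4\Delta}$-rich set with $pn\pm n^{0.6}$ labels, $pn/2\pm n^{0.6}$ lengths and $pn/2\pm n^{0.6}$ shifts.*

*Proof.* Include each resource independently with probability $p$. For given forms and a given coset, the expected number of suitable $t$ is at least $(n/2-O(1))p^{4\Delta}$. One resource affects this number by $O(1)$. There are only polynomially many choices of forms, so Lemma 11 and a union bound finish the proof. ∎

## 6. The proof of the main theorem

A *partial labelling* of a forest is an injection from some of its vertices into $\mathbb Z_n$, together with a system formed by some of the edges with both ends labelled. The other edges with both ends labelled are *single*, apart from possibly one special edge. Each single edge must have a proper length that it shares with no other edge.

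A resource is *used* if it is the label of a vertex, the length of an edge, or the shift of a pair.

### 6.1. Constants

Let $C_0$ be an absolute constant for which Proposition 7 holds for all $k\le5$, and put $L=10^9C_0$. Given $\Delta\ge2$, choose
$$1/\Delta,\ 1/L\gg\beta\gg p\gg\rho\gg\eta\gg1/n,$$
where each constant is sufficiently small in terms of those to its left. Let $\gamma=\frac13p^{4\Delta}$, and let the *reserve* $\mathcal R$ be given by Lemma 14.

### 6.2. Subtrees used in the labelling stages

Root $T$ at a vertex $r$, chosen of even degree if there is such a vertex. A lowest vertex whose subtree has at least $x\ge1$ vertices has at most $2\Delta x$ vertices in its subtree. Cut off such subtrees $Q_1,T_1,Q_0,T_0$, in this order, with
$$x=10\Delta\rho n,\qquad \rho n,\qquad 10\Delta\beta n,\qquad \beta n$$
respectively. The remaining tree $T_*$ contains $r$ and has at least $(1-10^{-4})n$ vertices.

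The five trees are joined by four edges. The ends of these edges outside $Q_0$ are the *border vertices*. The only border vertex in $Q_1$ is its root, and $T_1$ contains at most two. Put
$$m=\big\lfloor\big(pn-v(T_1)-v(Q_1)\big)/2\big\rfloor .$$

We are in the *leaf case* if $T_0$ has at least $v(T_0)/(4L+4)$ leaves, and in the *path case* otherwise. A path is *bare* if its interior vertices have degree two. An $N$-vertex tree with at most $l$ leaves contains at least $N/(L+1)-2l$ disjoint bare paths of length $L$ [11]. So in the path case $T_0$ contains at least $v(T_0)/(2L+2)$ of them.

### 6.3. Cells and terminals

In this subsection, a *new* resource is one outside $\mathcal R$ that has not been chosen before. We choose $O(pn)$ new resources in total.

Take three graphs from Lemma 10: one for labels, with $h=2m$, and one each for lengths and shifts, with $h=m$. In each graph, identify $Y$ with a set of new resources of that kind. Identify a subset of $Z$ with the members of $\mathcal R$ of that kind, and delete the rest of $Z$.

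We form *cells* $1,\dots,3m$, with indices taken cyclically. The three sets $X$ are divided so that each cell gets two vertices for labels, one for lengths and one for shifts. Cell $j$ also gets the following new resources:

- two private lengths and two private shifts;
- a *buffer* $B_j$ of four labels meeting every coset of $4\mathbb Z_n$;
- in the leaf case, six *parent labels*.

If $4\mid n$, cell 1 is *exceptional*. It gets two more private lengths, two more private shifts and five private labels. In the leaf case it also gets five more parent labels. We arrange that its labels include $u$, $u+n/2$, $u'$ and $u'+n/2$, with $u$ even and $u'$ odd. In the leaf case $u$ and $u'$ are parent labels and the other two are private. In the path case all four are private.

A *choice* for cell $j$ consists of distinct neighbours for its four vertices from the sets $X$, one label from $B_j$, and three labels from $B_{j-1}$. With the private resources, a choice provides six *loose labels*, three lengths and three shifts. For the exceptional cell these numbers are eleven, five and five.

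For each choice, fix a graph $\Gamma$. In the leaf case, $\Gamma$ is a perfect matching directed from the parent labels of the cell to the loose labels. In the path case, it is a directed cycle through the loose labels. For the exceptional cell we require $\Gamma$ to contain both $\{u,u+n/2\}$ and $\{u',u'+n/2\}$, and the choice also *selects* one of these two edges.

The unselected edges of $\Gamma$, with the lengths and shifts of the choice, form a task of size three or five. For every choice whose task has charge zero, take an absorber made of new resources, using Proposition 7. Each cell has fewer than $10^8$ absorbers.

We now turn $T$ into a forest $T'$ by changing $T_0$ into a forest $T_0'$. The vertices labelled along the way are the *terminals*. If $n\equiv2\pmod4$, we start by taking an edge of $T_0$ with no border end and giving its ends new labels $x$ and $x+n/2$.

**Leaf case.** For each parent label of a cell or an absorber, delete a leaf of $T$ lying in $T_0$, and give this label to its neighbour. If $r$ has even degree, also pick $2\Delta$ *spare leaves* of $T$ in $T_0$, which are not deleted. We choose the neighbours of all these leaves at distance at least three from each other, from the border vertices and from the special edge. This is possible since $p\ll\beta,1/\Delta,1/L$.

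**Path case.** Consider an absorber. Its Off system is a perfect matching on its labels. Take its On system, add the selected edge if there is one, and suppress the loose labels, which all have degree two. This gives a second perfect matching on the same labels. Lemma 9 provides $\alpha$, $\omega$ and $J$ for these two matchings.

For cell $j$, take a bare path $P_j$ in $T_0$, whose length $\ell_j$ we specify below, and delete its interior. Add a terminal for each label of each absorber of the cell. Then add a path of length three, with two unlabelled interior vertices,

- between the ends of each edge of each matching $J$;
- from the vertex $\omega$ of each absorber to the vertex $\alpha$ of the next;
- from one end of $P_j$ to the first $\alpha$, and from the last $\omega$ to the other end of $P_j$.

Suppose we add the On system of one absorber of the cell, its selected edge if there is one, and the Off systems of all the others. The result is a path between the ends of $P_j$. Its length does not depend on which absorber is On, and it is at most $L$. We take $\ell_j$ to be this length. (Each cell has at least one absorber, as Section 12 shows.) The paths $P_j$ are chosen disjoint from each other, from the border vertices and from the special edge.

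In both cases the construction has the following property.

> $(\ast)$ Make one choice of charge zero for each cell, with no resource chosen twice. Add to $T'$ the On systems of these choices, the selected edge if $4\mid n$, and the Off systems of all other absorbers. The resulting graph is isomorphic to $T$.

In the leaf case this follows from Definition 6(c): each parent label regains exactly one leaf.

Let $\mathcal H$ be the set of *held* resources, namely the new resources other than the labels of terminals. In each of the three graphs from Lemma 10 we have $|X|-|Y|=h$. So counting the vertices and edges added in $(\ast)$ shows that $\mathcal H$ contains exactly
$$v(T)-v(T')-2m\ \text{ labels},\qquad\big\lfloor (e(T)-e(T'))/2\big\rfloor-m\ \text{ lengths},\tag{1}$$
and as many shifts as lengths. The number $e(T)-e(T')$ is odd exactly when $4\mid n$. Hence
$$T'\text{ has an even number of edges, not counting its special edge if } n\equiv2\!\!\pmod 4.\tag{2}$$

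### 6.4. The labelling stages

In the leaf case, if $r$ has even degree, we call $r$ and the spare leaves *late*. Otherwise no vertex is late. Let $F_*$ be $T_*$ with the border vertices and late vertices removed.

Each of the following partial labellings of $T'$ extends the previous one. None of them uses a held resource or creates a further special edge.

**Lemma 15** (Stage A, anchoring). *The labelling of the terminals extends to a partial labelling $f^{\mathbf A}$ with no single edges that uses nothing from $\mathcal R$. Its labelled vertices are all but $O(\Delta)$ of those of $T_0'\cup Q_0$, and they include no border vertex and no late vertex.*

**Lemma 16** (Stage B, bulk labelling). *We can extend $f^{\mathbf A}$ to $f^{\mathbf B}$ by labelling all but at most $\eta n$ vertices of $F_*$, using nothing from $\mathcal R$, so that at most $\eta n$ edges are single and at most $3\Delta\eta n$ resources outside $\mathcal R\cup\mathcal H$ are unused.*

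**Lemma 17** (Stage C, cleaning). *We can extend $f^{\mathbf B}$ to $f^{\mathbf C}$ so that exactly the late vertices are unlabelled, no edge is single, every resource outside $\mathcal R\cup\mathcal H$ is used, and at most $100\Delta^2\rho n$ members of $\mathcal R$ are used.*

**Lemma 18** (Stage D, parity correction). *We can extend $f^{\mathbf C}$ to a labelling $f^{\mathbf D}$ of all of $T'$ with no single edges. In the leaf case, we can ensure that the labels of the vertices of even degree in $T$ have even sum.*

**Lemma 19** (Stage E, completion). *Given $f^{\mathbf D}$ as in Lemma 18, the tree $T$ has an orthogonal labelling.*

These five lemmas together prove Theorem 5.

## 7. Extending labellings

The following lemma is used in Stages A and C. It pairs each awkward edge with an edge of a subtree $Q$ that can be labelled freely from its root.

**Lemma 20.** *Let $F$ be a forest of maximum degree at most $\Delta$, in which the vertices of a set $K$ have distinct labels. Suppose that*

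(a) *no vertex outside $K$ has two neighbours in $K$;*

(b) *$Q$ is a rooted subtree of $F$ that meets $K$ exactly in its root, the other vertices of $Q$ have no neighbours outside $Q$, and $e(Q)\ge e(F)/2+\Delta$;*

(c) *the number of edges not inside $K$ is even.*

*Let $\mathcal S$ be a $\gamma'$-rich set containing no label of $K$, and suppose $v(F)\le\gamma'n/(50\Delta)$. Then the labelling extends to all of $F$ so that the edges not inside $K$ form a system, and all newly used resources lie in $\mathcal S$.*

*Proof.* If $n$ is even, delete from $\mathcal S$ the labels $b+n/2$ for all labels $b$ of $K$. We shall also delete each resource as we use it. At most $3v(F)$ resources are deleted in all. So at every step, any at most $4\Delta$ different forms can be given distinct values that remain in $\mathcal S$.

We identify labelled vertices with their labels. A *frontier edge* is an edge of $Q$ with exactly one labelled end.

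First we label the vertices outside $K\cup V(Q)$. Order them so that each has at most one earlier neighbour among them. By (a), the current vertex $y$ has at most two labelled neighbours. By (b), more than $\Delta$ vertices of $Q$ remain unlabelled throughout this phase. We give $y$ the label $t$, where $t$ is chosen as follows.

*No labelled neighbour.* Any available label will do.

*One labelled neighbour $a$.* Take a frontier edge with labelled end $u$, and label its other end $u+a-t$. This edge and $\{a,t\}$ form a pair of length $t-a$ and shift $u-t$. The four forms involved are different, so a suitable $t$ exists.

*Two labelled neighbours $a$ and $b$.* Exactly one of them lies in $K$, so $2(a-b)\ne0$.

Suppose there are frontier edges with distinct labelled ends $u$ and $v$. Exchanging $a$ and $b$ if necessary, we may assume $u+a\ne v+b$. Label the other ends $u+a-t$ and $v+b-t$. We get two pairs, with lengths $t-a,\ t-b$ and shifts $u-t,\ v-t$. Again all forms are different.

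Otherwise all frontier edges have the same labelled end $u$, and some unlabelled child of $u$ has a child. Label these two vertices $u+a-t$ and $u+a+b-2t$. We get two pairs, with lengths $t-a,\ t-b$ and shifts $u-t,\ u+a-2t$, and all forms are different.

After this phase, an even number of edges of $Q$ remain, by (c). We label them two at a time. If there are two frontier edges, with labelled ends $u$ and $v$ (possibly equal), label their other ends $u+t$ and $v-t$. This pair has length $t$ and shift $v-u-t$. If there is only one frontier edge, with labelled end $u$, label its other end $u+t$ and a child of that vertex $u+2t$. This pair has length $t$ and shift $t$. ∎

## 8. Stage A (Proof of Lemma 15)

Let $F$ be the union of $Q_0$ and $T_0'$, with the border vertices and spare leaves removed. Give the root of $Q_0$ an unused label outside $\mathcal R\cup\mathcal H$. Let $K$ consist of this root and the terminals. If the number of edges of $F$ not inside $K$ is odd, remove a non-root leaf of $Q_0$ from $F$.

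Condition (a) of Lemma 20 holds by the spacing of the terminals. Condition (b) holds for what remains of $Q_0$, since $v(Q_0)\ge5v(T_0)$. The unused resources outside $\mathcal R\cup\mathcal H$ form a $\frac14$-rich set, and $v(F)\le22\Delta^2\beta n$. So Lemma 20 applies. The only possible edge inside $K$ is the special edge, so no edge is single. ∎

## 9. Stage B (Proof of Lemma 16)

Let $A$, $D$ and $P$ be the sets of unused labels, lengths and shifts outside $\mathcal R\cup\mathcal H$. By (1) and Lemma 15, the number of used or held labels is $v(T_0)+v(Q_0)-2m\pm O(\Delta)$. The corresponding numbers of lengths and of shifts are half of this, up to $O(\Delta)$. By the choice of $m$,
$$|A|,\ 2|D|,\ 2|P|=v(F_*)\pm n^{2/3}.\tag{3}$$

These sets need not look random, so we first find suitable weights on the available pairs. This step is in the spirit of the regularity boosting of Glock, Kühn, Lo and Osthus [3]. Let $L_1,\dots,L_6$ be the following functions of $(u,d,s)\in\mathbb Z_n^3$:
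$$u,\qquad u+s,\qquad u+d,\qquad u+d+s,\qquad d,\qquad s.$$

**Lemma 21.** *Let $A_1,\dots,A_6\subseteq\mathbb Z_n$ each miss at most $\varepsilon n$ elements, where $\varepsilon=10^{-3}$. Let $\Omega$ be the set of triples with $L_i\in A_i$ for all $i$. There is a probability distribution $\mu$ on $\Omega$, with all values at most $2n^{-3}$, under which each $L_i$ is uniform on $A_i$.*

*Proof.* For a uniformly random triple, any two of the $L_i$ are independent and uniform. Hence $\mathbf P(\Omega\mid L_i=x)\ge1-5\varepsilon$ for every $x\in A_i$.

Consider the space of tuples $\varphi=(\varphi_1,\dots,\varphi_6)$, where $\varphi_i:A_i\to\mathbb R$ has mean zero, with the supremum norm. Extend each $\varphi_i$ by zero, and put $g_\varphi=\sum_j\varphi_j(L_j)$. Define a linear operator $M$ on this space by letting $(M\varphi)_i$ be the function
$$x\mapsto\mathbf E(\mathbf 1_\Omega\, g_\varphi\mid L_i=x)$$
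minus its mean on $A_i$.

Pairwise independence gives $\mathbf E(g_\varphi\mid L_i=x)=\varphi_i(x)$. Inserting the factor $\mathbf 1_\Omega$ changes this by at most $30\varepsilon\|\varphi\|$. So $\|M-I\|\le60\varepsilon$, and therefore $\|M^{-1}\|\le2$.

Let $b_i$ be the function $x\mapsto\mathbf P(\Omega\mid L_i=x)$ minus its mean on $A_i$, and take $\varphi=-M^{-1}b$. Then $\|\varphi\|\le10\varepsilon$, so $|g_\varphi|\le0.06$. For each $i$, the value $\mathbf E(\mathbf 1_\Omega(1+g_\varphi)\mid L_i=x)$ is constant on $A_i$. Normalising $\mathbf 1_\Omega(1+g_\varphi)$ gives $\mu$. ∎

By (3), we can apply Lemma 21 with $A_1=\dots=A_4=A$, and with $A_5$ and $A_6$ the sets of signed representatives of $D$ and $P$.

Put $\theta=\eta/7$. Repeatedly delete from $F_*$ a lowest vertex whose current subtree has more than $1/\theta$ vertices. This removes at most $\theta n$ vertices and leaves components of order at most $1/\theta$.

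Let $h$ be the number of isomorphism types of trees of order at most $1/\theta$. Let $c_\tau$ be the number of components of type $\tau$, and call $\tau$ *common* if $c_\tau\ge\theta^2n/h$. The components of the other types cover at most $\theta n$ vertices.

For each common $\tau$, put $q_\tau=c_\tau/v(F_*)$. Create a class $A_v$ for each vertex $v$ of $\tau$, and classes $D_e$ and $P_e$ for each edge $e$ of $\tau$. Independently place each member of $A$, $D$ and $P$ in at most one class of its kind, choosing each class belonging to $\tau$ with probability $q_\tau$. With high probability, $|A_v|=(1\pm\theta^2)c_\tau$ for all $v$ in all common types $\tau$.

Fix an edge $e=vw$ of a common type $\tau$. We form a weighted $6$-uniform hypergraph on resources. Consider each triple $(u,d,s)\in\Omega$ with $d\ne\pm s$ such that
$$u,\,u+s\in A_v,\qquad u+d,\,u+d+s\in A_w,\qquad d\in D_e,\qquad s\in P_e.$$
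It contributes weight $\frac12(1-\theta^3)c_\tau q_\tau^{-6}\mu(u,d,s)$ to the set of these six resources.

The expected total weight is $\frac12(1-\theta^3-o(1))c_\tau$. By Lemma 21 and (3), the expected weight at a resource, given that it lies in one of the four relevant classes, is at most $1-\theta^3+o(1)$.

Any two resources lie together in $O(n)$ triples, each of weight $O(n^{-2})$. So the weight at two distinct resources is $O(1/n)$. Moreover, moving one resource to another class changes the weight at any other resource by $O(1/n)$, and the total weight by $O(1)$. By Lemma 11, with high probability the following holds for all $\tau$ and $e$: the weight at each resource is at most $1$, and the total weight is at least $\frac12(1-2\theta^3)c_\tau$. Fix such an outcome.

Theorem 12 now gives, for each edge $e=vw$, a system with lengths in $D_e$ and shifts in $P_e$. Its edges form a matching between $A_v$ and $A_w$ of size at least $(1-\theta^2)c_\tau$. This matching misses at most $2\theta^2c_\tau$ labels in each of the two classes.

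Take the union of these matchings over the edges of $\tau$. As $\tau$ is a tree, each component of the union has at most one label in each class. A component is a copy of $\tau$ unless it contains a missed label, and there are at most $4\theta c_\tau$ missed labels. So we can keep exactly $\lceil(1-5\theta)c_\tau\rceil$ copies of $\tau$, and use them to label that many components of type $\tau$.

In total, at most $7\theta n=\eta n$ vertices of $F_*$ stay unlabelled. An edge is single only if its partner was discarded, and at most $6\theta n$ edges were discarded. Since $F_*$ has $O(\Delta)$ components, at least $v(F_*)-(\Delta+1)\eta n-O(\Delta)$ of its edges are paired. Together with (3), this gives the bound on the unused resources. ∎

## 10. Stage C (Proof of Lemma 17)

We use at most $100\Delta^2\rho n$ members of $\mathcal R$ in this stage. As $\rho\ll p$, the unused part of $\mathcal R$ stays $\gamma/2$-rich. Every resource that we choose below is taken from this part.

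Let $K_0$ consist of the root of $Q_1$, the border vertices in $T_1$, and their common neighbour if there are two of them at distance two. We label, one at a time, the vertices of $K_0$ and all unlabelled vertices outside $T_1\cup Q_1$ that are not late. There are at most $2\eta n$ such vertices. If the current vertex has labelled neighbours $a_1,\dots,a_k$, choose $t$ so that the label $t$ and the lengths $t-a_1,\dots,t-a_k$ are available and distinct. Label the vertex $t$. The new edges are single.

Next we make a list of disjoint *fragments*, each of which is a labelled vertex or a labelled edge.

- For each single edge $\{x,x+d\}$, choose a shift $s$ and labels $x+s$, $x+s+d$. List the partner edge $\{x+s,x+s+d\}$.
- For each unused length $d$ outside $\mathcal R\cup\mathcal H$, choose labels $x$, $x+d$. Then choose a partner for this edge as above, and list both edges.
- For each unused shift $s$ outside $\mathcal R\cup\mathcal H$, choose labels $x$, $x+s$. Then choose a length $d$ and labels $x+d$, $x+s+d$. List $\{x,x+d\}$ and $\{x+s,x+s+d\}$.
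- List each unused label outside $\mathcal R\cup\mathcal H$ as a vertex.

Each selection involves different forms in one variable, so richness allows it.

There are at most $20\Delta\eta n$ fragments, and $v(T_1)\ge\rho n$. So we can assign the fragments to vertices and edges of $T_1$ at distance at least three from each other and from $K_0$. Now no edge is single, and every resource outside $\mathcal R\cup\mathcal H$ is used.

Apply Lemma 20 with $F=T_1\cup Q_1$ and $Q=Q_1$, and with $K$ the set of labelled vertices of $F$. Conditions (a) and (b) hold by construction.

For (c), consider the edges of $T'$ that are not edges of $F$ outside $K$. Each of them is paired, special, or incident with a late vertex. If there are late vertices, they are incident with $\deg(r)+2\Delta$ edges, which is an even number. So (c) follows from (2), and Lemma 20 gives $f^{\mathbf C}$. ∎

## 11. Stage D (Proof of Lemma 18)

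Suppose no vertex is late. Then either we are in the path case or $T$ has no vertex of even degree, and we take $f^{\mathbf D}=f^{\mathbf C}$.

Otherwise, let $a_1,\dots,a_k$ be the labels of the neighbours of $r$, where $k\le\Delta$ is even. The $2\Delta$ spare leaves have distinct neighbours. So we can greedily choose $k$ spare leaves whose neighbours have labels $u_1,\dots,u_k$ with the sums $u_i+a_i$ distinct.

Label $r$ with $t$, and the $i$th chosen leaf with $u_i+a_i-t$. This creates $k$ pairs, with lengths $t-a_i$ and shifts $u_i-t$. The $3k+1$ forms involved are different. By richness we can take all these resources from the unused part of $\mathcal R$ and also prescribe the parity of $t$. All other vertices of even degree in $T$ are already labelled, so we can make the required sum even.

An even number of spare leaves remain. We label them two at a time from $\mathcal R$, giving leaves at $u$ and $v$ the labels $u+t$ and $v-t$, as in Lemma 20. ∎

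## 12. Stage E (Proof of Lemma 19)

All of $T'$ is labelled, no edge is single, and the unused resources are exactly the held ones and some members of $\mathcal R$. By (1), the unused part of $\mathcal R$ consists of exactly $2m$ labels, $m$ lengths and $m$ shifts. By Lemma 10, we can match these resources and the sets $Y$ perfectly to the sets $X$. This settles each cell's choice, apart from the buffer labels and the selected edge.

The charge of a task counts each loose label once in the leaf case. In the path case it counts each loose label twice, and so it is even. This remains true for the exceptional cell, since the selected edge has even sum when $4\mid n$. As $B_j$ meets every coset of $4\mathbb Z_n$, any other data for cell $j$ can be completed to a choice of charge zero by a suitable label of $B_j$. In particular every cell has an absorber, as claimed in Section 6.3.

Give cell 1 any label of $B_1$. For $j=2,\dots,3m$ in turn, give cell $j$ the three labels left in $B_{j-1}$ and a label of $B_j$ that makes its charge zero. Give cell 1 the three labels left in $B_{3m}$. It remains to make the charge of cell 1 zero. For odd $n$ this is automatic, so let $n$ be even.

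**Claim.** *The charge of cell 1 is even.*

*Proof.* We have seen this in the path case. In the leaf case, let $\sigma$ be the sum of the parent labels and loose labels of all cells. The other cells have charge zero and a selected edge has even sum. So it suffices to show that $\sigma$ is even.

Add to $f^{\mathbf D}(T')$ all Off systems and, for each cell, the full matching $\Gamma$. This gives a copy of $T$ with vertex set $\mathbb Z_n$. Add up $x+y$ over its edges $xy$, modulo two. By Lemma 18, the result is
$$\sum_{z\in\mathbb Z_n}\deg(z)\,z\equiv\sum_{z\in\mathbb Z_n}z+\sum_{\deg(z)\text{ even}}z\equiv n/2 .$$
On the other hand, each pair contributes an even amount, and the matchings $\Gamma$ contribute $\sigma$. The forest $T'$ contains a special edge exactly when $n/2$ is odd, and that edge has odd sum. So the result is also $\sigma+n/2$, and $\sigma$ is even. ∎

If $n\equiv2\pmod4$, then $4\mathbb Z_n=2\mathbb Z_n$ and the charge is zero. If $4\mid n$, the two ways to select an edge give charges differing by $2(u-u')\equiv2\pmod4$. One of them therefore gives charge zero.

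Every cell now has a choice of charge zero. By $(\ast)$, turning the corresponding absorbers On and all others Off extends $f^{\mathbf D}(T')$ to a copy of $T$ with distinct labels. By Definition 6, no length or shift is used by two pairs. Every edge lies in a pair, except for one special edge when $n$ is even. This is an orthogonal labelling of $T$. ∎

## 13. Concluding remarks

Conjecture 1 remains open for trees of unbounded degree. Our absorbers need linearly many leaves with distinct neighbours, or linearly many long bare paths. A tree made of a few large stars has neither. Even the following intermediate range, which is the range of degrees handled in [1], would need new absorbers.

**Question 22.** *Is there $c>0$ such that every large $n$-vertex tree of maximum degree at most $cn/\log n$ has an orthogonal labelling?*

One can also ask for ODCs by disconnected graphs, such as $2$-regular graphs on $n-1$ vertices together with an isolated vertex; see [4, 6]. By Section 1.2, these graphs have no orthogonal labelling when $n\equiv2\pmod4$. A general solution for them would have to give up the cyclic symmetry used here.
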